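\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Mean value and size of the 4-norm of Maa{\ss} forms of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$L^p$-norm, theta correspondence, moments of $L$-functions, amplification}
\subjclass[2020]{11F12, 11F27, 11F67}

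\begin{abstract}
Let $f$ run over the $L^2$-normalized Hecke--Maa{\ss} newforms of prime level $q$ and bounded spectral parameter. We prove an asymptotic formula for $\sum_f \|f\|_4^4$ with the main term predicted by the random wave model, the optimal bound $\sum_f \|f\|_4^{16} \ll q^{-3+\eps}$, and the bound $\|f\|_4^4 \ll q^{-0.8056}$ for every single $f$.
\end{abstract}

\maketitle

\section{Introduction}

The random wave model suggests that a Hecke eigenform on an arithmetic surface has a nearly Gaussian value distribution when its eigenvalue or the volume of the surface is large. The fourth moment is a natural test for this prediction, and Watson's formula \cite{Wat} links it to triple product $L$-functions. Essentially sharp upper bounds for the 4-norm of a Maa{\ss} form were proved by Ki \cite{Ki} for large eigenvalue on the modular surface, and by Fischer \cite{Fi} when the level is a high power of a fixed prime.

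Here we consider $X = X_0(q) = \Gamma_0(q)\backslash \mathbb{H}$ for large prime or squarefree $q$. Let $V = q^{1+o(1)}$ be its volume with respect to $y^{-2}dx\,dy$, let $\B^{\ast}(q)$ be the set of Hecke--Maa{\ss} newforms of level $q$, and write $\lambda_f = 1/4+t_f^2$ for the Laplace eigenvalue of $f$. It is convenient to work with the scale invariant quantity
\[
  \K(f) := V \|f\|_4^4/\|f\|_2^4 \geq 1,
\]
for which the Gaussian prediction is $3$. The number of $f \in \B^{\ast}(q)$ with $|t_f| \leq T$ is $O(VT^2)$, and Blomer \cite{Bl} proved for prime $q$ that
\begin{equation}\label{blomer}
  \sum_{|t_f| \leq T} \K(f) \ll_{T,\eps} q^{1+\eps}.
\end{equation}
This bound was extended to compact arithmetic surfaces by Khayutin, Nelson and Steiner \cite{KNS}. We strengthen \eqref{blomer} in three directions. The first is an asymptotic formula with a power saving.

\begin{theorem}\label{thm1}
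There is an absolute constant $\delta>0$ with the following property. Let $h$ be an even entire function such that $h(t) \ll e^{-4|t|}$ in every horizontal strip. Then for prime $q$ we have
\[
  \sum_{f \in \B^{\ast}(q)} h(t_f) \K(f) = 3 \sum_{f \in \B^{\ast}(q)} h(t_f) + O_h(q^{1-\delta}).
\]
\end{theorem}

\begin{cor}\label{cor1}
Fix $T \geq 1$ and normalize $\|f\|_2 = 1$ with respect to $y^{-2}dx\,dy$. As $q \to \infty$ through primes,
\[
  \sum_{f \in \B^{\ast}(q),\, |t_f| \leq T} \|f\|_4^4 \longrightarrow \frac{3}{2\pi}\int_0^T t\tanh(\pi t)\,dt .
\]
\end{cor}

The sum considered in \cite{Bl} also contains oldforms. They contribute $O(1/q)$, so that sum has the same limit. In the weight aspect, with an additional average over the weight, the value 3 was obtained by Khan \cite{Kh}.

Our second result says that \eqref{blomer} remains true when $\K(f)$ is raised to the fourth power. Throughout, $\vartheta = 7/64$ is the exponent of Kim and Sarnak \cite{KiS} towards the Ramanujan conjecture.

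\begin{theorem}\label{thm2}
Fix $T \geq 1$ and $\eps>0$. For squarefree $q$ we have
\[
  \sum_{f \in \B^{\ast}(q),\, |t_f| \leq T} \K(f)^4 \ll_{T,\eps} q^{1+\eps}.
\]
If $q$ is prime, the corresponding sum of $\K(f)^5$ is $O_{T,\eps}(q^{1+\vartheta/3+\eps})$.
\end{theorem}

The first bound is sharp apart from the factor $q^{\eps}$. In the normalization of Corollary \ref{cor1} it reads $\sum_f \|f\|_4^{16} \ll q^{-3+\eps}$. Hence for any $\kappa > 0$ at most $O(q^{1-16\kappa+\eps})$ of these forms satisfy $\|f\|_4 \geq q^{-1/4+\kappa}$, compared with $O(q^{1-4\kappa+\eps})$ in \cite{Bl}.

We turn to individual forms. For Maa{\ss} forms of prime level, the best bound in the literature appears to be $\K(f) \ll q^{1/2+\eps}$, due to Liu, Masri and Young \cite{LMY}. It also follows from the sup-norm bound of \cite{KNS}. For holomorphic forms of sufficiently large weight $k$, Buttcane and Khan \cite{BuK} showed that a bound $L(1/2,g) \ll q^{\beta+\eps}$ for all newforms $g$ of weight $2k$ and level $q$ implies $\K(f) \ll q^{\beta+\eps}$, and they expected the same for Maa{\ss} forms. We confirm this in \eqref{lind} below. The subconvexity record for Maa{\ss} forms of prime level is $\beta = 1/5+\vartheta/15 = 0.2072\ldots$, see \cite{BHKM}. For the 4-norm one can do better than that.

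\begin{theorem}\label{thm3}
Let $q$ be prime and $f \in \B^{\ast}(q)$ with $|t_f| \leq T$. Then
\[
  \K(f) \ll_{T,\eps} q^{\frac{3+\vartheta}{16}+\eps}, \qquad \text{where } \frac{3+\vartheta}{16} = \frac{199}{1024} = 0.1943\ldots.
\]
\end{theorem}

All three theorems are unconditional. We do not prove the conjectured bound $\K(f) \ll q^{\eps}$ for every $f$. By \eqref{lind} it would follow from the Lindel\"of hypothesis for central values of $L$-functions of degree two.

\medskip

The proofs do not use triple product $L$-functions. We obtain $f^2$ by integrating $f$ against a theta kernel which is essentially the product of a unary and a ternary theta series. This factorization comes from the work of Nelson, see \cite{N1}, and the use of the kernel for fourth moments is as in \cite{KNS}. The Rallis inner product formula and Bessel's inequality then show that, roughly,
\begin{equation}\label{rough}
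  \K(f) \approx 1+ \sum_{t_g \ll 1} m(f,g) L(1/2,g)
\end{equation}
with a non-negative matrix $m(f,g)$ whose row and column sums are bounded. In this way the moments of $\K(f)$ are controlled by those of $L(1/2,g)$, which gives Theorem \ref{thm2}.

Blomer and Khan \cite{BK} pointed out that their reciprocity formula would give a bound of Burgess strength for $L(1/2,g)$ if one knew that $g$ has many large Hecke eigenvalues. This is not known for general $g$. The observation behind Theorem \ref{thm3} is that the inequality $f^2 \geq 0$ forces it to be true for the forms $g$ that matter in \eqref{rough}. For Theorem \ref{thm1} we evaluate weighted column sums of $m(f,g)$ for most $g$, by means of a quantum ergodicity estimate in half-integral weight. The constant 3 comes out of an integration by parts (Lemma \ref{sumrule}), so that no normalizing constants have to be computed.

Sections \ref{secfour} and \ref{sectheta} provide the tools common to all three theorems. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{secmom} and \ref{secind}. Sections \ref{secqe} and \ref{secav} prepare the proof of Theorem \ref{thm1}, which is given in Section \ref{secmain}.

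\section{Fourier expansions}\label{secfour}

Up to the end of Section \ref{secmom} the level $q$ is squarefree; afterwards it is a sufficiently large prime. The values of $\eps$, of the exponent $A$ and of the positive absolute constant $c$ may change from line to line. A superscript as in $L^{(n)}$ or $L^S$ removes the Euler factors at the primes dividing $n$ or lying in $S$.

From now on $\langle\, ,\rangle$ and $\|\cdot\|$ on $X$ refer to the \emph{probability} measure $d\mu = V^{-1}y^{-2}dx\,dy$. Newforms are taken real-valued with $\|f\| = 1$, so that $\K(f) = \|f^2\|^2$. The Laplacian $\Delta$ is non-negative. A newform $f \in \B^{\ast}(q)$ has the expansion
\begin{equation}\label{rho}
  f(z) = \rho_f \sum_{n \neq 0} \lambda_f(n)\sqrt{y}K_{it_f}(2\pi|n|y)e(nx), \qquad |\rho_f|^2 = c_q \frac{\cosh(\pi t_f)}{L(1,\Ad f)},
\end{equation}
where $c_q \asymp 1$ depends only on $q$. We have $\lambda_f(n) \ll |n|^{\vartheta+\eps}$ and $|\Im t_f| \leq \vartheta$ by \cite{KiS}. By \cite{HL}, and by \cite{Li} applied to the lift $\Ad f$ of \cite{GJ},
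\begin{equation}\label{li}
  L(1,\Ad f)^{\pm 1} \ll (q(1+|t_f|))^{\eps}, \qquad \sum_{p \leq x} \lambda_f(p)^4 \ll x(xq(1+|t_f|))^{\eps}.
\end{equation}
The usual convexity bounds hold for $L(s,f)$ and $L(s,\Ad f)$, whose conductors are $q$ and $q^2$ (see \cite{Li}), and $L(1/2,f) \geq 0$ by \cite{LR}. An approximate functional equation and the spectral large sieve \cite{DI} give the well-known bound
\begin{equation}\label{fourth}
  \sum_{g \in \B^{\ast}(q),\, |t_g| \leq T} \bigl(1+L(1/2,g)^4\bigr) \ll q^{1+\eps}T^A \qquad (T \geq 1).
\end{equation}

Put $\hgt(z) = \max_{\gamma \in SL_2(\Z)} \Im \gamma z$, which always exceeds $1/2$. If $F$ denotes the projection of $f^2$ onto the continuous spectrum, we write $\mathcal{E}(f) = \langle (1+\Delta)F,F\rangle$.

\begin{lemma}\label{cusp}
Let $f \in \B^{\ast}(q)$ and $Y \geq 1/2$. Then
\begin{equation}\label{mass}
  \int_{\hgt \geq Y} f^2\,d\mu \ll Y^{-1}(q(1+|t_f|))^{\eps}
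\end{equation}
and
\begin{equation}\label{eis}
  \mathcal{E}(f) \ll \frac{(q(1+|t_f|))^{\eps}}{q}\int_{\R} |L(\tfrac12+it,\Ad f)|^2 (1+|t|)^3 e^{-\max(0,|t|-2|t_f|)}dt \ll q^{\eps}(1+|t_f|)^A .
\end{equation}
\end{lemma}

\textbf{Proof.} For $\Re s>1$ we have by \eqref{rho}
\[
  I(s) := \int_0^{\infty}\!\!\int_0^1 f(z)^2y^s\frac{dx\,dy}{y^2} = |\rho_f|^2\frac{\zeta^{(q)}(s)L(s,\Ad f)}{\zeta^{(q)}(2s)}\cdot\frac{\Gamma(\frac s2)^2\Gamma(\frac s2+it_f)\Gamma(\frac s2-it_f)}{4\pi^s\Gamma(s)}.
\]
In \eqref{mass} we may assume $Y>1$. The surface $X$ has one cusp of width $w$ for each $w \mid q$. An Atkin--Lehner involution maps the part of $\{\hgt \geq Y\}$ belonging to this cusp onto $\{0 \leq x \leq 1,\ y \geq Y/w\}$, and it preserves $f^2$. So the integral in \eqref{mass} is at most $V^{-1}\sum_{w \mid q}(w/Y)^{1+\eps}I(1+\eps)$, and \eqref{mass} follows from Stirling's formula. By unfolding and the same symmetry, $\int_X f^2E_{\mathfrak a}(\cdot,s)\,d\mu = V^{-1}I(s)$ for every cusp $\mathfrak a$. Hence
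\[
  \mathcal{E}(f) \ll q^{\eps-1}\int_{\R}(1+t^2)|I(\tfrac12+it)|^2dt,
\]
and \eqref{eis} follows from Stirling's formula and the convexity bound. \qed

\medskip

The next identity is the simplest of the sum rules used in the spectral bootstrap, see for instance \cite{BoH}.

\begin{lemma}\label{sumrule}
We have $\langle \Delta (f^2),f^2\rangle = \frac43\lambda_f\K(f)$.
\end{lemma}

\textbf{Proof.} The left hand side equals $4\int f^2|\nabla f|^2d\mu$. On the other hand, $\lambda_f\K(f) = \int \nabla f\cdot\nabla(f^3)\,d\mu = 3\int f^2|\nabla f|^2d\mu$. \qed

\section{Theta functions}\label{sectheta}

Let $G = PGL_2$ and let $Mp$ be the metaplectic double cover of $SL_2(\A)$. The automorphic quotients $[G]$, $[SL_2]$, $[Mp]$ carry probability measures, and the groups act on functions by right translation. By strong approximation we regard a function on $X$ as a function on $[G]$ or on $[SL_2]$. In particular $\hgt$ is defined on $[SL_2]$ and $[Mp]$. We write $K_p = SL_2(\Z_p)$, which for odd $p$ is a subgroup of $Mp$.

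Let $M$ be the space of $2\times 2$ matrices with the quadratic form $\det$. It is the orthogonal sum of the scalars and the space $M^0$ of matrices of trace zero. For the standard additive character we have the unitary Weil representations $\omega_1$, $\omega_3$ and $\omega_4 = \omega_1\otimes\omega_3$ of $Mp$ on the Schwartz spaces of $\A$, $M^0(\A)$ and $M(\A)$. The last one factors through $SL_2(\A)$. They commute with the action $(x\phi)(v) = \phi(x^{-1}vx)$ of $x \in G(\A)$. Haar measures give volume 1 to $\Z_p$, $M^0(\Z_p)$, $G(\Z_p)$ and $K_p$.

Let $R = \left(\begin{smallmatrix}\Z&\Z\\ q\Z&\Z\end{smallmatrix}\right)$ and define the function $\phi$ on $M(\A)$ by its local components
\[
  \phi_{\infty}\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right) = e^{-\pi(a^2+b^2+c^2+d^2)}, \qquad \phi_p = \one_{R_p}, \quad R_p = R\otimes\Z_p.
\]
Sorting by the parity of the trace we get $\phi = \phi'_0\otimes\phi''_0+\phi'_1\otimes\phi''_1$. Here $\phi'_{j,p}$ and $\phi''_{j,p}$ are the characteristic functions of $j/2+\Z_p$ and of $\{v \in M^0(\Q_p) : j/2+v \in R_p\}$, and the archimedean components are the restrictions of $\phi_{\infty}$. All these local functions are even. For $\sigma \in Mp$ and a cusp form $g$ on $[G]$ put
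\[
  \theta_j(\sigma) = \sum_{v \in \Q}(\omega_1(\sigma)\phi'_j)(v), \qquad \theta(g,\phi'')(\sigma) = \int_{[G]}\sum_{v \in M^0(\Q)}(\omega_3(\sigma)x\phi'')(v)\,g(x)\,dx.
\]
For a cusp form $g$ on $X$ we define
\[
  H_{g,j} = V\theta(g,\phi''_j), \quad \mathbf{H}_g = (H_{g,0},H_{g,1}), \quad N_g = \|\mathbf{H}_g\|^2, \quad \Theta_g = \theta_0H_{g,0}+\theta_1H_{g,1}.
\]
Then $\Theta_g$ is a function on $X$, namely $\Theta_g(\tau) = V\int_X\Theta(z,\tau)g(z)\,d\mu(z)$ with
\[
  \Theta(z,\tau) = \Im\tau\sum_{v \in R}\phi_{\infty}\bigl((\Im\tau)^{1/2}x_z^{-1}vx_z\bigr)e(\Re\tau\det v), \qquad x_z \in SL_2(\R),\ x_zi = z.
\]

We need three known results. The first is Shimizu's theta identity in the explicit form of \cite{Wat} and \cite[Section 1]{KNS}: for $f \in \B^{\ast}(q)$ we have $\langle\Theta(z,\cdot),f\rangle = \beta_ff(z)^2$ with $|\beta_f| = c(V|\rho_f|)^{-1}$. Integrating against $g$ we obtain
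\begin{equation}\label{shimizu}
  |\langle f^2,g\rangle|^2 = c|\rho_f|^2|\langle\Theta_g,f\rangle|^2 .
\end{equation}
Secondly, the unary theta functions satisfy
\begin{equation}\label{unary}
  \theta_j \ll \hgt^{1/4}, \qquad \langle\sigma\theta_i,\theta_j\rangle = c\langle\omega_1(\sigma)\phi'_i,\phi'_j\rangle \quad (\sigma \in Mp),
\end{equation}
see \cite{N2}. Thirdly, let $\pi$ be an irreducible cuspidal representation of $G(\A)$. By \cite{Wal} the lifts $\theta(g,\phi'')$ with $g \in \pi$ are cuspidal and span a representation $\tilde\pi$ that is zero or irreducible, and the lifts of different $\pi$ are orthogonal. For $g,g' \in \pi$ the Rallis inner product formula \cite{Qi, GQT} states that
\begin{equation}\label{rallis}
  \langle\theta(g,\psi_1),\theta(g',\psi_2)\rangle = c\,\frac{L^S(1/2,\pi)}{\zeta^S(2)}\int_{G(\Q_S)}\langle x\psi_1,\psi_2\rangle\langle xg,g'\rangle\,dx .
\end{equation}
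Here $S \supseteq \{2,\infty\}$ is any finite set of places such that for $p \notin S$ the forms $g,g'$ are fixed by $G(\Z_p)$ and the Schwartz functions $\psi_1,\psi_2$ have the component $\one_{M^0(\Z_p)}$.

The archimedean integral in \eqref{rallis} will occur twice, so we describe it in general. Let $\psi_1,\psi_2$ be Schwartz functions on $M^0(\R)$ or on $M(\R)$ that are invariant under conjugation by $O(2)$, and put
\begin{equation}\label{defk}
  k(x) = \langle x\psi_1,\psi_2\rangle .
\end{equation}
If $r$ is the hyperbolic distance from $i$ to $xi$, then conjugation by $x$ has the singular values $e^r$, $e^{-r}$ and 1, so $k(x) \ll e^{-r}$. Hence the Selberg transform $\hat k(t)$ is even and holomorphic in $|\Im t|<1/2$, and bounded in $|\Im t| \leq 1/3$. Let $\Omega_C$ be the Casimir operator of the conjugation action; all Casimir operators are normalized so as to correspond to $\Delta$. Replacing $\psi_1$ with $\Omega_C\psi_1$ multiplies $\hat k(t)$ by $1/4+t^2$. From this and the inversion formula we get
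\begin{equation}\label{khat}
  \hat k(t) \ll_A (1+|t|)^{-A} \quad (|\Im t| \leq 1/3,\ \text{any } A), \qquad k(1) = c\int_{\R}\hat k(t)\,t\tanh(\pi t)\,dt.
\end{equation}
Convolution with $k$ on $G(\R)$ multiplies an even Maa{\ss} form $g$ by $c\,\hat k(t_g)$ and annihilates odd forms.

\begin{lemma}\label{norm}
The cuspidal subspace of $L^2(X)$ has an orthonormal basis $\B \supseteq \B^{\ast}(q)$ such that each $g \in \B$ lies in an irreducible representation $\pi_g$, the vectors $\mathbf{H}_g$ are pairwise orthogonal, and
\[
  N_g \ll_A q^{\eps}(1+|t_g|)^{-A}L(1/2,g)
\]
for every $A$, where $L(s,g) := L(s,\pi_g)$.
\end{lemma}

\textbf{Proof.} In each $\pi$ we diagonalize the hermitian form $\langle\mathbf{H}_g,\mathbf{H}_{g'}\rangle$ on the finite-dimensional space of vectors that are functions on $X$. This defines $\B$. We apply \eqref{rallis} with $\psi_1 = \psi_2 = \phi''_j$ and $S = \{\infty\}\cup\{p \mid 2q\}$, and we bound the local operators
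\[
  Z_p = \int_{G(\Q_p)}\langle x\phi''_{j,p},\phi''_{j,p}\rangle\,\pi(x)\,dx .
\]
The intersection $R_p\cap xR_px^{-1}$ is an Eichler order, and if its level is $p^l$, then the inner product in the integrand equals $p^{-l}$. If $p = 2 \nmid q$, this gives $Z_2 = L_2(1/2,\pi)/\zeta_2(2) \ll 1$.

Let $p \mid q$. The image $I$ of $R_p^{\times}$ in $G(\Q_p)$ has volume $1/(p+1)$. The group $G(\Q_p)$ is the disjoint union of the sets $IwI$ and $W_pIwI$, where $W_p$ is the Atkin--Lehner element and $w$ runs over the affine Weyl group, which is generated by two reflections $w_0,w_1$. On these two sets $l-1$ is the length of $w$. Let $U_i$ be $p^{-1}$ times the Hecke operator of $Iw_iI$ on the $I$-fixed vectors, so $\|U_i\| \leq 1$. Summing over reduced words we find
\[
  Z_p = \frac{1+W_p}{p(p+1)}(1+U_0)\sum_{\nu \geq 0}(U_1U_0)^{\nu}(1+U_1).
\]
If $\pi_p$ is ramified, then $U_0 = U_1 = -1/p$, and
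\begin{equation}\label{steinberg}
  Z_p = \frac{p-1}{p(p+1)^2}(1+W_p).
\end{equation}
If $\pi_p$ is unramified, then $U_1U_0$ is a contraction on a two-dimensional space with trace $(\lambda_g(p)^2-2)/p$ and determinant $p^{-2}$. Its eigenvalues have modulus at most $p^{2\vartheta-1} \leq 2^{-1/2}$, so $\|(1-U_1U_0)^{-1}\| \ll 1$. In both cases $\|Z_p\| \ll p^{-2}$. The product of these bounds cancels the factor $V^2$ up to $q^{\eps}$. The archimedean factor is bounded by \eqref{khat}. \qed

\medskip

Together with \eqref{fourth}, applied to the divisors of $q$, the lemma shows that for every $A$
\begin{equation}\label{Nmom}
  \sum_{g \in \B}(1+|t_g|)^AN_g^k \ll_A q^{1+\eps} \qquad (1 \leq k \leq 4).
\end{equation}

\section{Higher moments}\label{secmom}

The following lemma is the precise version of the remark after \eqref{rough}.

\begin{lemma}\label{bessel}
Let $b_g \geq 0$ for $g \in \B$.

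{\rm a)} For $f \in \B^{\ast}(q)$ we have $\sum_g b_g|\langle\Theta_g,f\rangle|^2 \ll (q(1+|t_f|))^{\eps}\sup_gb_gN_g$.

{\rm b)} For fixed $k>2$ and all $Y \geq 1/2$ we have
\[
  \sum_{f \in \B^{\ast}(q)}\frac{1}{1+|t_f|}\Bigl(\sum_{g \in \B}b_g|\langle\one_{\hgt \geq Y}\Theta_g,f\rangle|^2\Bigr)^k \ll q^{\eps}Y^{1-k/2}\sum_{g \in \B}(b_gN_g)^k .
\]
\end{lemma}

\textbf{Proof.} Forms with $N_g = 0$ can be omitted. For a function $F$ on $X$ we have $\langle\Theta_g,F\rangle = \langle\mathbf{H}_g,(F\bar\theta_0,F\bar\theta_1)\rangle$. Bessel's inequality for the orthogonal system $(\mathbf{H}_g)$ and \eqref{unary} give
\begin{equation}\label{row}
  \sum_{g \in \B}N_g^{-1}|\langle\Theta_g,F\rangle|^2 \ll \int_X|F|^2\hgt^{1/2}d\mu .
\end{equation}
Part a) follows from this and \eqref{mass}.

For b) let $\chi$ be the characteristic function of $\{Y \leq \hgt<2Y\}$, and put $m(f,g) = N_g^{-1}|\langle\chi\Theta_g,f\rangle|^2$. By \eqref{row} and \eqref{mass}, and by Bessel's inequality for the system $\B^{\ast}(q)$, we have
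\[
  \sum_gm(f,g) \ll Y^{-1/2}(q(1+|t_f|))^{\eps}, \qquad \sum_fm(f,g) \leq N_g^{-1}\|\chi\Theta_g\|^2 \ll Y^{1/2}.
\]
H\"older's inequality gives
\[
  \Bigl(\sum_gb_gN_gm(f,g)\Bigr)^k \leq \Bigl(\sum_gm(f,g)\Bigr)^{k-1}\sum_g(b_gN_g)^km(f,g).
\]
Summing over $f$ proves b) with $\chi$ in place of $\one_{\hgt \geq Y}$. We apply this to $Y, 2Y, 4Y, \ldots$ and add the results by Minkowski's inequality. The series converges because $k>2$. \qed

\medskip

\textbf{Proof of Theorem \ref{thm2}.} Let $|t_f| \leq T$. By Lemma \ref{sumrule}, the part of the spectrum above $2\lambda_f$ contributes at most $\frac23\K(f)$ to $\|f^2\|^2 = \K(f)$. Since $\lambda_g \leq 2\lambda_f$ implies $|t_g| \leq 2T$, Parseval's identity, \eqref{eis} and \eqref{shimizu} yield
\[
  \K(f) \leq 3\Bigl(1+\mathcal{E}(f)+\sum_{\substack{g \in \B\\ |t_g| \leq 2T}}|\langle f^2,g\rangle|^2\Bigr) \ll_T q^{\eps}\Bigl(1+\sum_{\substack{g \in \B\\ |t_g| \leq 2T}}|\langle\Theta_g,f\rangle|^2\Bigr).
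\]
Lemmas \ref{norm} and \ref{bessel} (with $Y = 1/2$) now give
\begin{equation}\label{lind}
  \K(f) \ll_T q^{\eps}\Bigl(1+\max_{g \in \B,\,|t_g| \leq 2T}L(1/2,g)\Bigr)
\end{equation}
and, for $k>2$,
\[
  \sum_{|t_f| \leq T}\K(f)^k \ll_{T,k} q^{\eps}\Bigl(q+\sum_{g \in \B,\,|t_g| \leq 2T}L(1/2,g)^k\Bigr).
\]
For $k = 4$ we insert \eqref{fourth}. For $k = 5$ and prime $q$ we insert the bound $\sum_{g \in \B^{\ast}(q)}L(1/2,g)^5e^{-t_g^2} \ll q^{1+\vartheta/3+\eps}$ of \cite[Corollary 3]{BHKM}. \qed

\section{Individual forms}\label{secind}

From now on $q$ is prime. Fix a large integer $r$, on which implied constants in this section may depend. Let
\[
  L = q^{(1-\vartheta)/4}, \qquad P = L^{1/r}, \qquad a(g) = \frac{1}{|\mathcal{P}|}\sum_{p \in \mathcal{P}}\lambda_g(p)^2,
\]
where $\mathcal{P}$ is the set of primes in $[P,2P]$. The next lemma combines the amplified fourth moment of \cite{BK} with the device that is used in \cite{BHKM} to reduce the dependence on $\vartheta$.

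\begin{lemma}\label{amp}
If $g \in \B^{\ast}(q)$ and $a(g) \geq 1/2$, then $e^{-|t_g|^2}L(1/2,g) \ll q^{(3+\vartheta)/16+\eps}$.
\end{lemma}

\textbf{Proof.} We first recall the reciprocity formula \cite[Theorem 1]{BK} for the fourth moment at the central point. For coprime $u,v$ and a test function $\mathfrak h$ of the spectral parameter $t$ or the weight $k$, let
\[
  \mathcal{M}^+_{u,v}(\mathfrak h) = \frac{\varphi(u)}{u^2v^{1/2}}\int\frac{L(1/2,\pi)^4}{L(1,\Ad\pi)}\tilde L_u(\pi)\Lambda_{\pi}(v)\mathfrak h(\pi)\,d\pi, \qquad \Lambda_{\pi}(v) = \sum_{ab = v}\frac{\mu(a)}{a^{1/2}}\lambda_{\pi}(b).
\]
Here $\pi$ runs over the Maa{\ss} and holomorphic newforms of level dividing $u$, and over the Eisenstein series attached to $t \in \R$ and primitive characters $\chi$ with $\mathrm{cond}(\chi)^2 \mid u$. For the latter the quotient of $L$-values means $|L(\frac12+it,\chi)|^8/|L(1+2it,\chi^2)|^2$. The factor $\tilde L_u(\pi)$ is $O(u^{\eps})$, and it equals 1 for newforms of level exactly $u$. The sum $\mathcal{M}^-_{u,v}$ is defined similarly, without the holomorphic forms and with each Maa{\ss} form weighted by its parity. If $\mathfrak h$ is admissible in the sense of \cite{BK}, then
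\begin{equation}\label{recip}
  \mathcal{M}^+_{q,\ell}(\mathfrak h) = \sum_{\pm}\mathcal{M}^{\pm}_{\ell,q}(\mathfrak h^{\pm})+O\bigl((q\ell)^{\eps}(\ell^{-1}+q^{-1})\bigr),
\end{equation}
where the transforms $\mathfrak h^{\pm}$ are $O((1+|t|)^{-15})$ and $O(k^{-15})$, respectively. We fix one of the admissible functions constructed in \cite{BK} that is non-negative on the whole spectrum and satisfies $\mathfrak h(t) \gg e^{-|t|^2}$ on Maa{\ss} forms.

Let $\ell<q$. The forms of level one and the Eisenstein series contribute $O(q^{\eps-1})$ to the left hand side of \eqref{recip}. The holomorphic forms and the Eisenstein series contribute $O(q^{\eps-1/2})$ to the right hand side. For the former this follows from Deligne's bound and the large sieve, for the latter from the fourth moment and the convexity bound for Dirichlet $L$-functions. We pass from $\Lambda_{\pi}$ to $\lambda_{\pi}$ by $\lambda_{\pi}(\ell) = \sum_{ab = \ell}a^{-1/2}\Lambda_{\pi}(b)$, and obtain
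\begin{equation}\label{twisted}
  \sum_{\pi\text{ new of level }q}\frac{L(1/2,\pi)^4}{L(1,\Ad\pi)}\mathfrak h(\pi)\lambda_{\pi}(\ell) \ll \frac{q^{\eps}}{\ell^{1/2}}\Bigl(q+q^{1/2}\ell+q^{1/2}\sum_{d \mid \ell}\mathcal{R}(d)\Bigr),
\end{equation}
where
\[
  \mathcal{R}(d) = \sum_{g' \in \B^{\ast}(d)}L(1/2,g')^4\,\frac{1+|\lambda_{g'}(q)|}{(1+|t_{g'}|)^{14}} .
\]
For $D \ll q^{1/2}$ we have
\[
  \sum_{d \leq D}\sum_{g' \in \B^{\ast}(d)}\frac{L(1/2,g')^6}{(1+|t_{g'}|)^{14}} \ll q^{\eps}D^2, \qquad \sum_{d \leq D}\sum_{g' \in \B^{\ast}(d)}\frac{1+\lambda_{g'}(q)^2}{(1+|t_{g'}|)^{14}} \ll q^{1/2+\eps}D.
\]
The first bound follows from \cite[Theorem 2]{BHKM}, which states that the sixth moment over $d \leq D$ and $|t_{g'}| \leq T$ is $O(D^{2+\eps}T^{8+\eps})$. For the second, the Kuznetsov formula with test function $(1+t^2)^{-2}$ and Weil's bound show that the inner sum is $O(q^{\eps}(d+q^{1/2}))$. By H\"older's inequality and $\lambda_{g'}(q) \ll q^{\vartheta}$ we get
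\[
  \sum_{d \leq D}\mathcal{R}(d) \ll q^{\eps}D^{4/3}(q^{1/2+\vartheta}D)^{1/3} = D^{5/3}q^{1/6+\vartheta/3+\eps}.
\]
By partial summation the same bound holds for $\sum_{\ell \leq D}\sum_{d \mid \ell}\mathcal{R}(d)$.

Now let $g$ be as in the lemma. By the convexity bound we may assume $|t_g| \leq \log q$. The primes $p \in \mathcal{P}$ with $|\lambda_g(p)| \geq 1/2$ contribute at least $1/4$ to $a(g)$. By \eqref{li} and Cauchy's inequality there are $\gg Pq^{-\eps}$ of them. Let $\mathcal{L}$ be the set of products of $r$ distinct such primes, and put
\[
  \mathcal{A}(\pi) = \sum_{\ell \in \mathcal{L}}\mathrm{sgn}(\lambda_g(\ell))\lambda_{\pi}(\ell), \qquad \text{so that} \quad \mathcal{A}(g) \gg Lq^{-\eps}.
\]
The Hecke relations express $\mathcal{A}(\pi)^2$ as a sum of terms $\pm\lambda_{\pi}(\ell_1\ell_2/e^2)$ with $\ell_1,\ell_2 \in \mathcal{L}$ and $e \mid (\ell_1,\ell_2)$. For given $e$ the argument is of size $(L/e)^2$, and each value occurs $O(q^{\eps})$ times. Hence \eqref{twisted} gives
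\[
  \sum_{\pi\text{ new of level }q}\frac{L(1/2,\pi)^4}{L(1,\Ad\pi)}\mathfrak h(\pi)\mathcal{A}(\pi)^2 \ll q^{\eps}\bigl(qL+q^{1/2}L^3+q^{(2+\vartheta)/3}L^{7/3}\bigr) \ll q^{1+\eps}L.
\]
All terms are non-negative. Keeping only $\pi = g$ we find $e^{-|t_g|^2}L(1/2,g)^4 \ll q^{1+\eps}/L$. \qed

\medskip

\textbf{Proof of Theorem \ref{thm3}.} Let $F = e^{-\Delta}(f^2)$. The heat kernel is positive, so $F \geq 0$. By Lemma \ref{sumrule}, the spectral measure of $f^2$ has total mass $\K(f)$ and mean eigenvalue $\frac43\lambda_f$. Jensen's inequality therefore gives
\[
  \|F\|^2 \geq e^{-8\lambda_f/3}\K(f) \gg_T \K(f).
\]
For $p \neq q$, the value of $p^{1/2}T_pF$ at a point is a sum of $p+1$ non-negative values of $F$. Its square is at least the sum of their squares, and so $\|T_pF\|^2 \geq \|F\|^2$. We average over $p \in \mathcal{P}$ and expand spectrally. The eigenvalue of $T_p$ is $(p+1)p^{-1/2}$ on constants and at most 2 in absolute value on Eisenstein series, so
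\[
  \|F\|^2 \leq O(P+\mathcal{E}(f))+\sum_{g \in \B}a(g)e^{-2\lambda_g}|\langle f^2,g\rangle|^2 .
\]
The terms with $a(g)<1/2$ contribute at most $\frac12\|F\|^2$ and can be absorbed into the left hand side. For the others we use $a(g) \ll P$, \eqref{shimizu} and Lemmas \ref{norm} and \ref{bessel}a). This yields
\[
  \K(f) \ll_T Pq^{\eps}\Bigl(1+\sup_{g \in \B,\ a(g) \geq 1/2}e^{-2\lambda_g}L(1/2,g)\Bigr).
\]
Oldforms contribute $O(1)$ to the supremum, and newforms are covered by Lemma \ref{amp}. Since $r$ is arbitrarily large, the theorem follows. \qed

\section{Quantum ergodicity in half-integral weight}\label{secqe}

We show that most of the forms $H_{g,j}$ are equidistributed with respect to a given test function of small level. The method of averaging the test function by Hecke operators is modelled on \cite{BLL}, and the use of two Hecke operators for each prime goes back to \cite{IS}. In this section $P = q^{1/40}$, and $\mathcal{P}$ is again the set of primes in $[P,2P]$.

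\begin{lemma}\label{qe}
Let $T \geq 1$ and $j \in \{0,1\}$. Let $g$ run over the forms in $\B^{\ast}(q)$ with $|t_g| \leq T$ and $N_g \neq 0$. Put $u_g = N_g^{-1/2}H_{g,j}$, and choose $u'_g \in \tilde\pi_g$ with $\|u'_g\| \leq 1$. Let $\Psi$ be a measurable function on $[SL_2]$ with $|\Psi| \leq 1$. If $\Psi$ and all $u'_g$ are fixed by $K_p$ for $p \in \mathcal{P}$, then
\[
  \sum_g\Bigl|\langle\Psi u_g,u'_g\rangle-\langle u_g,u'_g\rangle\int_{[SL_2]}\Psi\Bigr|^2 \ll_{\eps} T^4q^{1-1/40+\eps}.
\]
\end{lemma}

\textbf{Proof.} Subtracting the mean, we may assume $\int\Psi = 0$ and $|\Psi| \leq 2$. The $u_g$ are orthogonal cusp forms of norm at most 1. They are fixed by a group $K' = \prod_pK'_p$ of volume $\asymp 1/q$, where $K'_2$ is a fixed open subgroup, $K'_q$ consists of the matrices in $K_q$ that are upper triangular modulo $q$, and $K'_p = K_p$ otherwise. They have weight $-1/2$ and spectral parameter $t_g/2$, cf.\ \cite{KaS}. So if $\mathcal{D}$ denotes minus the sum of the squares of an orthonormal basis of $\mathfrak{sl}_2(\R)$, for the standard $SO(2)$-invariant inner product, they are eigenfunctions of the elliptic operator $\mathcal{D}$ with eigenvalue $O(T^2)$.

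\emph{The amplifier.} We identify $SL_2(\Q_p)/K_p$ with the vertices at even distance from the origin in the $(p+1)$-regular tree. Shimura's Hecke operator $T_{p^2}$ can be normalized to be a self-adjoint convolution operator $A_{p,1}$ whose kernel $a_{p,1}$ is supported on the sphere of radius 2, where it has absolute value $(p^2+p)^{-1/2}$. Then the kernel $a_{p,2}$ of $A_{p,2} = A_{p,1}^2-1$ is supported on the spheres of radius 2 and 4, with constant absolute value on each. The adjacency operator of the tree has norm $2\sqrt p$. Hence convolution with $|a_{p,1}|$ has norm at most 3 on $\ell^2$ of the tree, and convolution with $|a_{p,2}|$ has norm at most 9. Put
\[
  \mathcal{T} = \sum_{p \in \mathcal{P}}(A_{p,1}\Psi A_{p,1}+A_{p,2}\Psi A_{p,2}).
\]
As $\tilde\pi_g$ is irreducible, $u_g$ and $u'_g$ are eigenfunctions of $A_{p,1}$ with the same real eigenvalue $\xi$. Since $\xi^2+(\xi^2-1)^2 \geq 3/4$, we get $|\langle\Psi u_g,u'_g\rangle| \ll |\mathcal{P}|^{-1}\|\mathcal{T}u_g\|$. It therefore suffices to show
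\begin{equation}\label{hs}
  \sum_g\|\mathcal{T}u_g\|^2 \ll T^4qP.
\end{equation}

We can write $\mathcal{T}u(\sigma) = \sum_{\alpha \in \mathcal{C}}b(\sigma,\alpha)u(\sigma\alpha)$, where $\mathcal{C}$ consists of 1 and of representatives of the vertices at distance $2,4,6,8$ in the trees for $p \in \mathcal{P}$. Let $\beta(\sigma) = \sum_{\alpha}|b(\sigma,\alpha)|^2$. Each $\alpha \neq 1$ belongs to a single prime, so the norm bounds above give $\beta(\sigma) = |b(\sigma,1)|^2+O(P)$. Moreover,
\[
  b(\sigma,1) = \sum_{p \in \mathcal{P}}\sum_{\alpha}\bigl(|a_{p,1}(\alpha)|^2+|a_{p,2}(\alpha)|^2\bigr)\Psi(\sigma\alpha).
\]
The inner sum is a combination, with bounded coefficients, of the averages of $\Psi$ over the spheres of radius 2 and 4. On $K_p$-invariant functions of mean zero in $L^2([SL_2])$ these averaging operators have norm $O(p^{2\vartheta-1})$, which is $O(p^{-1/2})$. We conclude
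\begin{equation}\label{beta}
  \int_{[SL_2]}\beta \ll P, \qquad \beta \ll P^2 .
\end{equation}

\emph{Large height.} If $\hgt(\sigma)>q^3$, then $\hgt(\sigma\alpha)>q^2$ for all $\alpha \in \mathcal{C}$. A point of height $y>q^2$ lies on a closed horocycle of length $O(q/y)$ at level $K'$, on which $u_g$ has mean zero. Wirtinger's inequality gives $\int_{\hgt>q^2}|u_g|^2 \ll q^{-2}\langle\mathcal{D}u_g,u_g\rangle \ll q^{-2}T^2$. Since trivially $\|\mathcal{T}\| \ll P^5$, the region $\hgt>q^3$ contributes $O(T^4P^{10}/q)$ to \eqref{hs}.

\emph{Small height.} Fix a compact neighbourhood $U$ of 1 in $SL_2(\R)$. Let $u = \sum_gz_gu_g$ with $\sum_g|z_g|^2 = 1$. By the Sobolev inequality in dimension three,
\[
  |\mathcal{T}u(\sigma)|^2 \leq \beta(\sigma)\sum_{\alpha \in \mathcal{C}}|u(\sigma\alpha)|^2 \ll q\beta(\sigma)\sum_{\alpha \in \mathcal{C}}\int_{\sigma\alpha UK'}\bigl(|u|^2+|\mathcal{D}u|^2\bigr).
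\]
The sets $\sigma\alpha UK'$ are disjoint in $SL_2(\A)$. Their union covers no point of $[SL_2]$ more than $\nu(\sigma)$ times, where $\nu(\sigma)$ is the number of $\gamma \in SL_2(\Q)$ with $\sigma^{-1}\gamma\sigma \in \mathcal{C}UK'U^{-1}\mathcal{C}^{-1}$. By duality,
\begin{equation}\label{local}
  \sum_g|\mathcal{T}u_g(\sigma)|^2 \ll T^4q\,\beta(\sigma)\nu(\sigma).
\end{equation}
To estimate $\nu$, write $\sigma = \sigma_{\infty}\kappa$, where $\sigma_{\infty}i$ lies in the standard fundamental domain, with imaginary part $y = \hgt(\sigma)$, and $\kappa$ is uniformly distributed in $\prod_pK_p$. If $\gamma$ is counted by $\nu(\sigma)$, then $m\gamma$ is integral for some $m = (pp')^4$ with $p,p' \in \mathcal{P}$. Its upper right entry is $O(y)$ and its other entries are $O(1)$. There are $O(P^{34}y)$ such matrices. In addition we must have $\kappa_q^{-1}\gamma\kappa_q \in K'_q$. If $\gamma \not\equiv \pm1 \pmod q$, this holds with probability at most $2/(q+1)$, because $\gamma$ has at most two fixed points on $\mathbb{P}^1(\mathbb{F}_q)$. If $\gamma \equiv \pm1 \pmod q$, then $m \ll q^{1/5}$ forces $\pm\gamma$ to be upper triangular unipotent with upper right entry in $(q/m)\Z$. Apart from $\pm1$ there are $O(P^{10}y/q)$ such matrices. Integrating against $y^{-2}dy$ we obtain
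\[
  \int_{\hgt \leq q^3}(\nu-2) \ll P^{34}q^{-1}\log q .
\]
By \eqref{beta} and \eqref{local}, the region $\hgt \leq q^3$ contributes $O(T^4(qP+P^{36}\log q))$ to \eqref{hs}. This proves the lemma. \qed

\section{Averages of $L$-functions}\label{secav}

To pass between natural and harmonic weights we approximate $L(1,\Ad f)^{\pm1}$ by short Dirichlet polynomials, in the spirit of \cite{KM}.

\begin{lemma}\label{regular}
There is an absolute constant $0<\eta<1/10$ such that all but $O(q^{1/2})$ of the forms $f \in \B^{\ast}(q)$ with $|t_f| \leq q$ satisfy $\mathcal{E}(f) \ll q^{-\eta}(1+|t_f|)^A$ and
\begin{equation}\label{short}
  L(1,\Ad f)^{\pm1} = \sum_{n \leq Z}a_n^{\pm}\lambda_f(n^2)+O(q^{\eps}Z^{-\eta}) \qquad (1 \leq Z<q).
\end{equation}
The coefficients $a_n^{\pm} \ll n^{\eps-1}$ depend only on $n$ and $Z$.
\end{lemma}

We call these forms \emph{regular}. For any $f$, regular or not, the sum in \eqref{short} is $O(Z)$.

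\medskip

\textbf{Proof.} A newform of prime level is not dihedral, so $\Ad f$ is cuspidal on $GL_3$ by \cite{GJ}. Its analytic conductor is $O(q^4)$. By \cite{Ra} it determines $f$ up to a twist, and hence uniquely, since no non-trivial twist has level $q$. Thorner and Zaman \cite{TZ} proved that the $L$-functions of all cuspidal representations of $GL_3$ with analytic conductor at most $Q$ have altogether $O((QH)^{c(1-\beta)})$ zeros in $\Re s>\beta$, $|\Im s| \leq H$. So if $\eta$ is small enough, then for all but $O(q^{1/2})$ forms $L(s,\Ad f)$ has no zero in $\Re s>1-2\eta$, $|\Im s| \leq q$. For these forms the Borel--Carath\'eodory and three circles theorems give
\[
  L(s,\Ad f)^{\pm1} \ll q^{\eps} \qquad (\Re s \geq 1-\eta,\ |\Im s| \leq q/2).
\]
The functional equation and the Phragm\'en--Lindel\"of principle in $\eta \leq \Re s \leq 1-\eta$ yield $L(\frac12+it,\Ad f) \ll q^{1/2-\eta+\eps}(1+|t|+|t_f|)^A$. With \eqref{eis} this gives the bound for $\mathcal{E}(f)$.

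Fix a smooth function $W$ on $[0,\infty)$ that equals 1 near 0 and vanishes on $[1,\infty)$. We weight the $n$-th term of the Dirichlet series of $L(1,\Ad f)^{\pm1}$ by $W(n/Z)$, apply Mellin inversion, and move the part $|\Im s| \leq q/2$ of the contour to $\Re s = 1-\eta$. This gives \eqref{short}. The shape of the coefficients follows from
\[
  L_p(s,\Ad f) = \zeta_p(2s)\sum_{\nu \geq 0}\frac{\lambda_f(p^{2\nu})}{p^{\nu s}} = \Bigl(1-\frac{\lambda_f(p^2)}{p^s}+\frac{\lambda_f(p^2)}{p^{2s}}-\frac{1}{p^{3s}}\Bigr)^{-1}
\]
for $p \neq q$. \qed

\begin{lemma}\label{first}
Let $J$ be a fixed even function, holomorphic and rapidly decaying in $|\Im t| \leq 1/3$, such that $\int_{\R}J(t)t\tanh(\pi t)\,dt = 0$. Let $1 \leq n<q$ and $m \mid (2n)^{\infty}$. Then
\[
  \sum_{g \in \B^{\ast}(q)\ \mathrm{even}}J(t_g)L^{(2nq)}(1/2,g)\lambda_g(m) \ll nm^{1/3}q^{1-\eta/30}.
\]
\end{lemma}

\textbf{Proof.} We first show that for $q \nmid k$
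\begin{equation}\label{kuz}
  \sum_{g \in \B^{\ast}(q)\ \mathrm{even}}\frac{J(t_g)\lambda_g(k)}{L(1,\Ad g)} \ll k^{1/4+\eps}.
\end{equation}
We use the Kuznetsov formula for even forms as stated in \cite[Section 2]{Bl}. The diagonal term vanishes by our assumption on $J$, and oldforms and Eisenstein series contribute $O(k^{\vartheta+\eps})$. The Bessel transforms of $J$ are $O(x^{1/2+2\eps})$. This is trivial for $x \geq 1$, and for $x \leq 1$ it follows by moving the contour to $\Im t = -1/4-\eps$. By Weil's bound the Kloosterman sums contribute
\[
  \ll q\sum_{q \mid l}l^{-1/2+\eps}(\sqrt k/l)^{1/2+2\eps} \ll k^{1/4+\eps}.
\]
The formula is usually stated for test functions holomorphic in a wider strip. To justify its use here, apply it to the convolution of $J$ with $ue^{-\pi u^2t^2}$ and let $u \to \infty$. These functions are entire and decay rapidly in $|\Im t| \leq 1/3$, uniformly in $u \geq 1$, so the above bounds give dominated convergence.

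Let $Z = q^{1/20}$. In the sum of the lemma we insert the factor $L(1,\Ad g)^{-1}\sum_{\ell \leq Z}a^+_{\ell}\lambda_g(\ell^2)$. For regular $g$ we use \eqref{short} and \eqref{fourth}, and for the remaining $g$ the convexity bound. The total error is $O(nm^{1/3}q^{\eps}(qZ^{-\eta}+q^{3/4}Z))$. Next, with $N = q^{6/5}$, a contour shift to the line $\Re s = 0$ gives
\[
  L^{(2nq)}(1/2,g) = \sum_{(r,2nq) = 1}\frac{\lambda_g(r)}{r^{1/2}}e^{-r/N}+O\bigl(nq^{\eps}(q/N)^{1/2}(1+|t_g|)^2\bigr).
\]
The error term contributes $O(nm^{1/3}Zq^{9/10+\eps})$. Finally, $\lambda_g(m)\lambda_g(r)\lambda_g(\ell^2)$ is a sum of $O(q^{\eps})$ values $\lambda_g(k)$ with $k \leq mr\ell^2$ and $q \nmid k$. By \eqref{kuz} the remaining sum is $O(m^{1/3}ZN^{3/4+\eps})$, and $N^{3/4} = q^{9/10}$. \qed

\section{The asymptotic formula}\label{secmain}

We now prove Theorem \ref{thm1}. Implied constants may depend on $h$.

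\subsection{Reduction to a twisted sum}

Lemma \ref{sumrule} gives $\langle(\Delta-2\lambda_f)f^2,f^2\rangle = -\frac23\lambda_f\K(f)$. In the spectral expansion of the left hand side the constant function contributes $-2\lambda_f$. Hence
\begin{equation}\label{three}
  -\tfrac23\lambda_f(\K(f)-3) = \sum_{g \in \B}(\lambda_g-2\lambda_f)|\langle f^2,g\rangle|^2+O(\lambda_f\mathcal{E}(f)).
\end{equation}
So we have to show that the right hand side is small on average. Put
\[
  h^{\ast}(t) = \frac{h(t)\cosh(\pi t)}{1/4+t^2}, \qquad \mathcal{S}(f) = \sum_{g \in \B}(\lambda_g-2\lambda_f)|\langle\Theta_g,f\rangle|^2 .
\]
The function $h^{\ast}$ is even and entire, and it decays exponentially in horizontal strips. By \eqref{three}, \eqref{shimizu}, \eqref{rho}, \eqref{eis} and Lemma \ref{regular},
\begin{equation}\label{step1}
  \sum_{f \in \B^{\ast}(q)}h(t_f)(\K(f)-3) \ll \Bigl|\sum_{f \in \B^{\ast}(q)}\frac{h^{\ast}(t_f)\mathcal{S}(f)}{L(1,\Ad f)}\Bigr|+q^{1-\eta}.
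\end{equation}
Let $B_Y(f) = \sum_g(1+\lambda_g)|\langle\one_{\hgt \geq Y}\Theta_g,f\rangle|^2$, so that $\mathcal{S}(f) \ll \lambda_fB_{1/2}(f)$. Lemma \ref{bessel}b) and \eqref{Nmom} give
\begin{equation}\label{BY}
  \sum_{f \in \B^{\ast}(q)}(1+|t_f|)^{-1}B_Y(f)^4 \ll q^{1+\eps}Y^{-1}.
\end{equation}
We insert \eqref{short} into \eqref{step1}. By H\"older's inequality and \eqref{BY}, the resulting error is $O(q^{1+\eps}Z^{-\eta})$ for the regular forms and $O(Zq^{5/8+\eps})$ for the others. We will show that
\begin{equation}\label{goal}
  \Sigma(n) := \sum_{f \in \B^{\ast}(q)}h^{\ast}(t_f)\lambda_f(n^2)\mathcal{S}(f) \ll n^{11}q^{1-\delta_0} \qquad (n \leq q^{1/100})
\end{equation}
with $\delta_0 = \min(1/500,\eta/30)$. Theorem \ref{thm1} then follows on choosing $Z = q^{\delta_0/20}$.

\subsection{Completing the spectrum}

Let $Y = q^{1/50}$, and let a superscript $Y$ denote multiplication by $\one_{\hgt<Y}$. Replacing $\Theta_g$ with $\Theta_g^Y$ changes $\mathcal{S}(f)$ by
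\[
  O\bigl(\lambda_f\bigl(B_{1/2}(f)^{1/2}B_Y(f)^{1/2}+B_Y(f)\bigr)\bigr).
\]
By \eqref{BY} it changes $\Sigma(n)$ by $O(nq^{1+\eps}Y^{-1/8})$.

Let $D_g$ be the bounded operator on $L^2(X)$ obtained by composing $T_{n^2}$ with the spectral multiplier $h^{\ast}(t)(\lambda_g-2(1/4+t^2))$. The truncated sum is the contribution of the newforms to the spectral expansion of $\sum_{g \in \B}\langle D_g\Theta_g^Y,\Theta_g^Y\rangle$. The rest of this expansion involves the constant function, the oldforms, of which there are $O(T^2)$ with spectral parameter up to $T$, and two integrals over the functions $V^{1/2}E_{\mathfrak a}(\cdot,1/2+it)$. If $F$ is one of these functions and $t$ its spectral parameter, then $\|F^Y\|^2 \ll (1+|t|)\log q$; for Eisenstein series this follows from the Maa{\ss}--Selberg relations \cite{Iw}. By \eqref{row}, Lemma \ref{norm} and the convexity bound,
\[
  \sum_{g \in \B}(1+\lambda_g)|\langle\Theta_g^Y,F\rangle|^2 \ll q^{1/4+\eps}Y^{1/2}(1+|t|).
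\]
So the missing terms amount to $O(n^2q^{1/4+\eps}Y^{1/2})$. Since $\|\Theta_g^Y\|^2 \ll Y^{1/2}N_g$, the oldforms $g$ can be removed with the same error. Therefore
\begin{equation}\label{step2}
  \Sigma(n) = \sum_{g \in \B^{\ast}(q)}\langle D_g\Theta_g^Y,\Theta_g^Y\rangle+O(n^2q^{1-1/400+\eps}).
\end{equation}

\subsection{Separating the two theta functions}

We realize $D_g$ as a convolution on the group $SL_2(\R)\times\prod_{p \mid n}SL_2(\Q_p)$. The operator $T_{n^2}$ is convolution with $n^{-1}$ times the characteristic function of the set of $\sigma \in \prod_{p \mid n}SL_2(\Q_p)$ for which $n\sigma$ is integral. The functions $h^{\ast}(t)$ and $(1/4+t^2)h^{\ast}(t)$ are the Selberg transforms of kernels $\varkappa$ and $\Delta\varkappa$ on $SL_2(\R)$ which decay faster than any power of the matrix norm. So $D_g$ has a kernel
\[
  D_g(\sigma) = \lambda_gD^{(0)}(\sigma)-2D^{(1)}(\sigma),
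\]
where $D^{(0)}$ and $D^{(1)}$ are independent of $g$ and have $L^1$-norm $O(n^2)$.

Fix $\sigma$ in the above group and choose a lift to $Mp$, denoted by the same letter. Then
\[
  \langle\sigma\Theta_g^Y,\Theta_g^Y\rangle = \sum_{i,j}\langle\Psi_{ij}\cdot\sigma H_{g,i},H_{g,j}\rangle, \qquad \Psi_{ij} = (\sigma\theta_i^Y)\overline{\theta_j^Y}.
\]
The function $\Psi_{ij}$ lives on $[SL_2]$ and is fixed by $K_p$ for $p \nmid 2n$. By \eqref{unary} it is $O(Y^{1/2})$, and since $\|\theta_j-\theta_j^Y\| \ll Y^{-1/4}$, its mean is $c\langle\omega_1(\sigma)\phi'_i,\phi'_j\rangle+O(Y^{-1/4})$. As $n<q^{1/40}$, we can apply Lemma \ref{qe} with $u'_g = N_g^{-1/2}\sigma H_{g,i}$ and a multiple of $\overline{\Psi}_{ij}$, for dyadic values of $T$. With Cauchy's inequality and \eqref{Nmom} we obtain, uniformly in $\sigma$,
\begin{multline*}
  \sum_{g \in \B^{\ast}(q)}(1+\lambda_g)\Bigl|\langle\sigma\Theta_g^Y,\Theta_g^Y\rangle-c\sum_{i,j}\langle\omega_1(\sigma)\phi'_i,\phi'_j\rangle\langle\sigma H_{g,i},H_{g,j}\rangle\Bigr|\\
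  \ll q^{1+\eps}\bigl(q^{-1/80}Y^{1/2}+Y^{-1/4}\bigr) \ll q^{1-1/400+\eps}.
\end{multline*}
We have $\sigma H_{g,i} = V\theta(g,\omega_3(\sigma)\phi''_i)$, so we can apply \eqref{rallis} with $S = \{\infty\}\cup\{p \mid 2nq\}$. The sum over $i,j$ then reassembles the function $\phi$ and the representation $\omega_4$. Thus \eqref{step2} becomes
\begin{equation}\label{step3}
\begin{split}
  \Sigma(n) = {}& cV^2\sum_{g \in \B^{\ast}(q)}\frac{L^S(1/2,g)}{\zeta^S(2)}\int_{G(\Q_S)}\int D_g(\sigma)\langle x\omega_4(\sigma)\phi,\phi\rangle\langle xg,g\rangle\,d\sigma\,dx\\
  &+O(n^2q^{1-1/400+\eps}).
\end{split}
\end{equation}

\subsection{The local integrals}

The double integral in \eqref{step3} converges absolutely and factors over the places in $S$.

\emph{The archimedean place.} Let $\xi = \int\varkappa(\sigma)\omega_4(\sigma)\phi_{\infty}\,d\sigma$. This is a Schwartz function on $M(\R)$, invariant under left and right multiplication by $SO(2)$ and under conjugation by $O(2)$. Let $\Omega_L$ and $\Omega_R$ be the Casimir operators for left and right multiplication by $SL_2(\R)$. It is classical that both agree with the Casimir operator of $\omega_4$; for $\phi_{\infty}$, and hence for $\xi$, this is checked by direct differentiation. So the archimedean factor vanishes for odd $g$, and for even $g$ it equals $cJ(t_g)$, where $J = \hat k$ and
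\[
  k(x) = \langle x(\Omega_C-\Omega_L-\Omega_R)\xi,\phi_{\infty}\rangle .
\]
This is a function of the type \eqref{defk}, and it depends only on $h$.

We claim that $k(1) = 0$. Write the Casimir element as $X_0^2-X_1^2-X_2^2$, where $X_0$ spans $\mathfrak{so}(2)$ and $X_1,X_2$ are symmetric matrices. Conjugation is the diagonal of the left and right actions, so
\[
  \Omega_C-\Omega_L-\Omega_R = 2(X_0^LX_0^R-X_1^LX_1^R-X_2^LX_2^R).
\]
We have $X_0^R\xi = 0$. For $i = 1,2$ the function $X_i^LX_i^R\xi$ is a sum of two functions of weights $\pm2$ under left multiplication by $SO(2)$, and so it is orthogonal to $\phi_{\infty}$. This proves the claim. By \eqref{khat}, the function $J$ satisfies the assumptions of Lemma \ref{first}.

\emph{The place $q$.} By \eqref{steinberg} the local factor is $(1+w_g)(q-1)/(q(q+1)^2)$, where $w_g = \pm1$ is the Fricke eigenvalue. For even $g$ this eigenvalue is the root number, so $L(1/2,g) = 0$ unless $w_g = 1$. We may therefore replace $1+w_g$ with 2. The factor is then independent of $g$, and its product with $V^2$ is bounded.

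\emph{The primes $p \mid 2n$.} Let $p^a \,\|\, n$ with $a \geq 0$. If $p^a\sigma$ is integral, the Iwasawa decomposition shows that $|\omega_4(\sigma)\phi_p| \leq p^{2a}\one_{p^{-a}R_p}$. For $x \in G(\Z_p)\diag(p^l,1)G(\Z_p)$ it follows that
\[
  |\langle x\omega_4(\sigma)\phi_p,\phi_p\rangle| \leq p^{6a}\mathrm{vol}(R_p\cap xR_px^{-1}) \ll p^{6a-l}.
\]
The inner product is constant on this double coset, which acts on $g$ by $p^{l/2}(\lambda_g(p^l)-p^{-1}\lambda_g(p^{l-2}))$, the second term being absent for $l<2$. Hence the product of the local factors at the primes $p \mid 2n$ has the form
\[
  \sum_{m \mid (2n)^{\infty}}\gamma(m)\lambda_g(m), \qquad \gamma(m) \ll n^9m^{-1/2},
\]
with coefficients independent of $g$.

Altogether, by Lemma \ref{first}, the first term on the right hand side of \eqref{step3} is
\[
  \ll n^9\sum_{m \mid (2n)^{\infty}}\frac{1}{m^{1/2}}\Bigl|\sum_{g \in \B^{\ast}(q)\ \mathrm{even}}J(t_g)L^{(2nq)}(1/2,g)\lambda_g(m)\Bigr| \ll n^{11}q^{1-\eta/30}.
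\]
This proves \eqref{goal}, and with it Theorem \ref{thm1}. \qed

\subsection{Proof of Corollary \ref{cor1}}

For $u>0$ we apply Theorem \ref{thm1} with $h(t) = e^{-u(1/4+t^2)}$. By the Selberg trace formula \cite{Iw}, $V^{-1}\sum_{f \in \B^{\ast}(q)}h(t_f)$ tends to $\frac{1}{2\pi}\int_0^{\infty}h(t)t\tanh(\pi t)\,dt$ as $q \to \infty$. So the Laplace transforms of the positive measures $V^{-1}\sum_f\K(f)\delta_{\lambda_f}$ converge for every $u>0$. The limit is the Laplace transform of the image of $\frac{3}{2\pi}t\tanh(\pi t)\,dt$ on $[0,\infty)$ under $t \mapsto 1/4+t^2$. This measure has no atoms, so by the continuity theorem for Laplace transforms the masses of the interval $[0,1/4+T^2]$ converge as well. \qed

\begin{thebibliography}{BHKM}

\bibitem[Bl]{Bl} V. Blomer, \emph{On the 4-norm of an automorphic form}, J. Eur. Math. Soc. \textbf{15} (2013), 1825--1852.

\bibitem[BHKM]{BHKM} V. Blomer, P. Humphries, R. Khan, M. Milinovich, \emph{Motohashi's fourth moment identity with non-archimedean test functions and applications}, Compos. Math. \textbf{156} (2020), 1004--1038.

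\bibitem[BK]{BK} V. Blomer, R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. \textbf{168} (2019), 1109--1177.

\bibitem[BoH]{BoH} J. Bonifacio, K. Hinterbichler, \emph{Bootstrap bounds on closed Einstein manifolds}, J. High Energy Phys. (2020), no. 10, 069.

\bibitem[BLL]{BLL} S. Brooks, E. Le Masson, E. Lindenstrauss, \emph{Quantum ergodicity and averaging operators on the sphere}, Int. Math. Res. Not. (2016), 6034--6064.

\bibitem[BuK]{BuK} J. Buttcane, R. Khan, \emph{$L^4$-norms of Hecke newforms of large level}, Math. Ann. \textbf{362} (2015), 699--715.

\bibitem[DI]{DI} J.-M. Deshouillers, H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem[Fi]{Fi} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.

\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. \textbf{198} (2014), 739--831.

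\bibitem[GJ]{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. \textbf{140} (1994), 161--181.

\bibitem[Iw]{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd edition, Amer. Math. Soc., 2002.

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^{\infty}$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem[KaS]{KaS} S. Katok, P. Sarnak, \emph{Heegner points, cycles and Maass forms}, Israel J. Math. \textbf{84} (1993), 193--227.

\bibitem[Kh]{Kh} R. Khan, \emph{On the fourth moment of holomorphic Hecke cusp forms}, Ramanujan J. \textbf{34} (2014), 421--431.

\bibitem[KNS]{KNS} I. Khayutin, P. Nelson, R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi \textbf{12} (2024), e11.

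\bibitem[Ki]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

\bibitem[KiS]{KiS} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. \textbf{16} (2003), 139--183.

\bibitem[KM]{KM} E. Kowalski, P. Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. \textbf{100} (1999), 503--542.

\bibitem[LR]{LR} E. Lapid, S. Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $SO_{2n+1}$}, Ann. of Math. \textbf{157} (2003), 891--917.

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem[LMY]{LMY} S.-C. Liu, R. Masri, M. Young, \emph{Subconvexity and equidistribution of Heegner points in the level aspect}, Compos. Math. \textbf{149} (2013), 1150--1174.

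\bibitem[N1]{N1} P. Nelson, \emph{Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, Forum Math. Sigma \textbf{8} (2020), e44.

\bibitem[N2]{N2} P. Nelson, \emph{The spectral decomposition of $|\theta|^2$}, Math. Z. \textbf{298} (2021), 1425--1447.

\bibitem[Qi]{Qi} Y. Qiu, \emph{The Whittaker period formula on metaplectic $SL_2$}, Trans. Amer. Math. Soc. \textbf{371} (2019), 1083--1117.

\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. \textbf{152} (2000), 45--111.

\bibitem[TZ]{TZ} J. Thorner, A. Zaman, \emph{An unconditional $GL_n$ large sieve}, Adv. Math. \textbf{378} (2021), 107529.

\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. \textbf{59} (1980), 1--132.

\bibitem[Wat]{Wat} T. Watson, \emph{Rankin triple products and quantum chaos}, Ph.D. thesis, Princeton University, 2002, arXiv:0810.0425.

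\end{thebibliography}

\end{document}
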